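\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\hB}{\widehat B}
\newcommand{\tN}{\widetilde N}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[A Lefschetz theorem for spherical conic metrics]
{A Lefschetz theorem for moduli spaces of spherical metrics with one conic point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
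We study the global topology of the space of metrics of curvature one, on a closed surface of
genus $g$, with one conic point of prescribed angle $2\pi\beta$. We prove that the Teichm\"uller
space of these metrics is $(g-3)$-connected for every admissible $\beta$ which is not an odd
integer, and that its reduced homology vanishes in the same range for the remaining $\beta$.
Thus the forgetful map to $\calM_{g,1}$, whose degree tends to infinity with $\beta$, is
highly connected, uniformly in the angle. This identifies the fundamental group of the moduli
space with the mapping class group, and its stable cohomology with the one given by the
Madsen--Weiss theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented surface of genus $g$ and let $p\in M$. We ask for the shape of the
space of all metrics of curvature $1$ on $M$ which have a conic singularity of angle $2\pi\beta$
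at $p$. By the Gau\ss--Bonnet formula, such a metric has area
\begin{equation}\label{e:GB}
A = 2\pi(\beta+1-2g),
\end{equation}
so we assume that $\beta>2g-1$. Let $\calS(\beta)$ be the space of these metrics up to isotopies
fixing $p$. Let $\calT$ be the Teichm\"uller space of $(M,p)$ and $\Gamma$ its mapping class group.
Passing to the conformal class gives the forgetful map $\calS(\beta)\to\calT$, and hence a map
\[
F\colon \calS(\beta)/\Gamma\longrightarrow \calT/\Gamma=\calM_{g,1}
\]
of moduli spaces. Homotopy and homology groups of these quotients are meant in the orbifold
(that is, equivariant) sense.

For hyperbolic conic metrics, and for flat ones up to scale, the corresponding map is a bijection
\cite{Tr1,Tr2}. For spherical metrics it is not. Mazzeo and Zhu \cite{MZ} analyzed the local
obstruction, which is present when $2$ is an eigenvalue of the Friedrichs Laplacian. They also
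drew attention to the global questions behind it: how the space of solutions folds over the space
of conformal structures, how it breaks into components, and where the obstructed metrics lie.
The folding is substantial. If $4\pi k<A<4\pi(k+1)$, the formula of Chen and Lin \cite{CL2} gives
the value
\begin{equation}\label{e:degree}
\binom{k+2g-1}{k}
\end{equation}
for the Leray--Schauder degree of the curvature equation in each conformal class. In genus one,
Eremenko, Mondello and Panov \cite{EMP} showed that the moduli space is a surface whose genus
grows quadratically in $\beta$. One might therefore expect that in every genus its topology
becomes more complicated, in every dimension, as the angle grows. Our main result says that this
does not happen in dimensions up to $g-3$.

\begin{theorem}\label{t:main}
Let $g\geq 3$ and $\beta>2g-1$. If $\beta$ is not an odd integer, then $\calS(\beta)$ is
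$(g-3)$-connected. If $\beta$ is an odd integer, then $\widetilde H_i(\calS(\beta);\ZZ)=0$ for
$i\leq g-3$.
\end{theorem}

Since $\calT$ is contractible, this is a theorem of Lefschetz type for $F$. It determines the
basic invariants of the moduli space.

\begin{theorem}\label{t:stable}
Let $g\geq 3$ and $\beta>2g-1$.
\begin{enumerate}
\item[a)] The map $F$ induces isomorphisms on integral homology in degrees $\leq g-3$.
\item[b)] If $\beta$ is not an odd integer and $g\geq4$, then $\pi_1(\calS(\beta)/\Gamma)\cong\Gamma$,
and $\pi_i(\calS(\beta)/\Gamma)=0$ for $2\leq i\leq g-3$.
\item[c)] If $g\geq 6$, then in degrees $\leq (2g-3)/3$ the ring $H^*(\calS(\beta)/\Gamma;\QQ)$ agrees
with the polynomial ring $\QQ[\psi,\kappa_1,\kappa_2,\dots]$ on the tautological classes of
$\calM_{g,1}$.
\end{enumerate}
\end{theorem}

It also shows that the obstruction studied in \cite{MZ} cannot be avoided by the choice of angle.

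\begin{theorem}\label{t:spec}
If $g\geq3$ and $\beta>2g+1$ is not an odd integer, then some metric in $\calS(\beta)$ has $2$ in the
spectrum of its Friedrichs Laplacian.
\end{theorem}

The proof is Morse theory for the area function on $X=\bigcup_\beta\calS(\beta)$. This function is not
proper, even modulo $\Gamma$, and the issue is to understand its critical points at infinity. There
are two main steps. In the first, we cut $X$ off where a systole becomes small. An elementary lemma
about inscribed polygons shows that the area can be decreased, without decreasing the systole,
except at metrics which are uniformly close after rescaling to flat surfaces with $k$ planar ends.
The topology of $\calS(\beta)$ therefore changes only at the walls $A=4\pi k$. The change is governed
by the sign of a renormalized area $D$ on the space of these flat surfaces.

In the second step we show that the change occurs only in high dimensions. The space of flat
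surfaces is foliated by complex manifolds, and along the leaves $D$ is a Hermitian form with at least
$g-1$ positive and $g-1$ negative directions. The planar ends give vectors in the tangent lines at
marked points of a curve. By the positivity of the cotangent line bundles on the Deligne--Mumford
space, these vectors yield plurisubharmonic barriers, and a Levi form argument then applies.

Several ingredients are borrowed. Voronoi graphs of spherical surfaces were used systematically by
Mondello and Panov \cite{MP2}, and Morse theory with the systole goes back to Schmutz Schaller
\cite{SS}. The foliation and the Hermitian area form are due to Veech \cite{Ve} and Thurston
\cite{Th}. That a renormalized area decides on which side of a wall bubbling occurs is familiar
from the blow-up analysis of mean field equations, cf.\ \cite{CL1,CLW}. The use of the Levi form to
prove Lefschetz theorems comes from Andreotti and Frankel \cite{AF}; see \cite{GM} for the noncompact
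case. The positivity theorem is Keel's \cite{Ke}.

We treat only one conic point, and we do not claim that the range $g-3$ is optimal.

The sections are arranged as follows. Earlier work is recalled in \S2, and \S3 sets up holonomy
coordinates, Delaunay decompositions and the flat limit. In \S4 we locate the critical points at
infinity, and in \S5 we deal with the coaxial metrics, which lie on the walls. The Lefschetz theorem
for flat surfaces is proved in \S6. In \S7 we cross the walls and prove the three theorems.

\section{Spherical metrics with large cone angles}

Troyanov \cite{Tr2} proved existence in every conformal class in the subcritical range, which for us
is $A<4\pi$. When all cone angles are below $2\pi$, the deformation theory is due to Mazzeo and
Wei\ss\ \cite{MW}. For larger angles, solutions can blow up at certain critical values, which for one
conic point are the odd integers $\beta$. Away from those values, compactness was proved by Bartolucci
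and Tarantello \cite{BT}, existence in positive genus by Bartolucci, De Marchis and Malchiodi
\cite{BDM}, and the degree was computed in \cite{CL2}. Mazzeo and Zhu \cite{MZ} showed that the
forgetful map is a local diffeomorphism wherever $2$ is not an eigenvalue. At the other metrics they
described the deformations in which conic points split.

The geometric study of the moduli spaces was begun by Mondello and Panov. They found the constraints
on the angles in genus zero \cite{MP1}, proved that the forgetful map is proper for noncritical angles,
and gave examples in genus zero with many components \cite{MP2}. The representation spaces which serve
as local models are studied in \cite{MP3}.

The torus with one conic point is by far the best understood case, because of its link with the
Lam\'e equation. We mention the work of Lin and Wang \cite{LW} and of Chai, Lin and Wang \cite{CLW},
the recent counting results \cite{ChL,ChZ}, and the survey \cite{Er}. The closest predecessor of the
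present paper is \cite{EMP}, where the moduli space in genus one is determined by cutting each torus
into two congruent triangles. We know of no earlier computation of the fundamental group or of the
stable homology in higher genus.

\section{Holonomy and Delaunay decompositions}

From now on $g\geq3$. We fix a torsion-free subgroup of finite index in $\Gamma$. It acts freely and
properly on $\calT$, and hence on all the spaces below. The words \emph{invariant} and \emph{cocompact}
refer to this subgroup, and all vector fields and cutoff functions are taken to be invariant.

\subsection{A family of geometries}\label{ss:family}
For $\kappa\geq0$, let $G_\kappa$ be the group of M\"obius transformations preserving the metric
$|dz|/(1+\kappa|z|^2/4)$ of curvature $\kappa$. These groups form a smooth family, with
$G_\kappa\cong SO(3)$ for $\kappa>0$ and $G_0$ the group of Euclidean motions. They preserve the chordal
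distance
\[
|z-w|\,(1+\kappa|z|^2/4)^{-1/2}(1+\kappa|w|^2/4)^{-1/2}.
\]

\begin{definition}
A \emph{$\kappa$-structure} is a positively oriented $(G_\kappa,\CC\mathbb P^1)$-structure on
$M\setminus\{p\}$ whose developing map $f$ has, up to $G_\kappa$, the form $t^\beta$ in some complex
coordinate $t$ at $p$, with $\beta>0$. We write $\calX_\kappa$ for the space of isotopy classes of
$\kappa$-structures, and $\calX=\bigcup_{\kappa\geq0}\calX_\kappa$. The topology is that of convergence of
developing maps.
\end{definition}

Thus $\calX_1=X$, and rescaling identifies $\calX_\kappa$ with $X$ for each $\kappa>0$. When $\kappa=0$,
the map $f$ may have simple poles, at finitely many points $w_1,\dots,w_k$ of $M$. The structure is then
a flat metric with a conic point at $p$ and a planar end at each $w_j$, and Gau\ss--Bonnet gives
$\beta=2g-1+2k$. Accordingly $\calX_0=\bigsqcup_{k\geq0}B_k$. By \cite{Tr1}, a flat metric with these
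singularities is determined up to scale by the pointed curve $(M,p,w_1,\dots,w_k)$, and depends
continuously on it. In particular $B_0\cong\calT\times\RR_+$ is contractible.

A \emph{framing} is a choice of tangent direction at $p$. It singles out a branch $t^\beta$ of $f$. The
holonomies $P_i,Q_i\in G_\kappa$ of standard generators $a_i,b_i$, based near $p$, then satisfy
\begin{equation}\label{e:rel}
c(0)=0,\qquad\text{where } c=\prod_{i=1}^g[P_i,Q_i],
\end{equation}
and $c$ is the rotation through $2\pi\beta$. By the Ehresmann--Thurston principle, each nearby solution
$(\kappa',P_i',Q_i')$ of \eqref{e:rel} is realized by a nearby structure on the complement of a small disc
around $p$, uniquely up to isotopy. If $2\pi\beta'$ is the new rotation angle, then $f^{1/\beta'}$ is single
valued and close to $t$ near the boundary, so the cone can be glued back in. Hence the space of framed
structures is locally homeomorphic to the solution set of \eqref{e:rel}, and we give it this real analytic
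structure. It is a circle bundle over $\calX$, and a change of framing conjugates the holonomy by a
rotation.

\subsection{The Delaunay decomposition}
We use the canonical stratification of a projective surface, due to Thurston and to Kulkarni and Pinkall
\cite{KP}. A maximal disc is an open subset of the universal cover of $M\setminus\{p\}$ which $f$ maps
bijectively onto a round disc, and which is maximal with this property. In our situation its ideal boundary
consists of finitely many, and at least two, lifts of $p$. Take their convex hull in the hyperbolic metric
of the disc. The theorem is that these hulls partition the universal cover.

A hull with two vertices is an arc. It is essential, because its ends have distinct images under $f$. The
resulting arcs in $M$ are disjoint, so they fall into finitely many isotopy classes $e$. Each class fills a
crescent of some angle $\varphi_e>0$. The other hulls are polygons inscribed in circles. Collapsing the
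crescents gives a cell decomposition of $M$ with the single vertex $p$, the \emph{Delaunay decomposition}.
For $\kappa>0$ it is dual to the Voronoi graph of \cite[\S4]{MP2}.

A \emph{Delaunay triangulation} is obtained by adding \emph{diagonals} to the cells; for these we put
$\varphi_e=0$. It has $4g-2$ triangles and $6g-3$ edges, and $\sum\varphi_e=\pi\beta$. The vertices of each
triangle develop to three distinct points. In particular the holonomy does not preserve $\{0,\infty\}$. The
structure is recovered from these triples and the angles $\varphi_e$ by gluing ideal triangles and crescents.
Under a small deformation the crescents persist, and only the cells can be subdivided. Thus the decomposition
of a structure near $x$ refines that of $x$.

Let $\lambda_e$ be the chordal distance between the developed ends of $e$. It is a smooth positive function
near $x$. A \emph{cut system} is a set $J$ of $2g$ edges of a Delaunay triangulation which cuts $M$ into a
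disc. Equivalently, the other edges form a spanning tree of the dual graph. Put
\[
\sigma=\min_e\lambda_e,\qquad N_J^2=\sum_{e\in J}\lambda_e^2,\qquad N=\min_J N_J .
\]
We think of $\sigma$ as a systole and of $N$ as the size of the triangulation. Minimal cut systems are
modelled on the greedy systems of loops of \cite{ErW}.

\begin{lemma}\label{l:compact}
\begin{enumerate}
\item[i)] No shortest edge, and no edge of a minimal cut system, is a diagonal. Hence $\sigma$ and $N$ are
well defined and continuous on $\calX$. Near $x$ they are the minima of those $\lambda_e$ and $N_J$ which are
minimal at $x$.
\item[ii)] Every edge of a Delaunay triangulation satisfies $\lambda_e\leq 4gN$.
\item[iii)] For each $C$, the set $\{\kappa\leq1,\ \beta\leq C,\ \sigma\geq1/C,\ N\leq C\}\subset\calX$ is cocompact.
In particular $\{A\leq C,\ \sigma\geq1/C\}\subset X$ is cocompact.
\end{enumerate}
\end{lemma}

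\begin{proof}
A diagonal $e$ cuts off from its cell a polygon inscribed in at most a half circle. All other sides of this
polygon are strictly shorter than $e$, so $e$ is not shortest. Suppose that $e\in J$. The path in the dual
tree joining the two triangles adjacent to $e$ must cross one of these other sides, say $e'$. Exchanging $e$
for $e'$ gives a cut system with smaller $N_J$. This proves i).

Part ii) is the triangle inequality in the developed $4g$-gon cut out by a minimal $J$.

For iii), there are finitely many triangulations modulo the group. By ii), the triples, normalized to have
one vertex at $0$, range over a compact set of triples of distinct points. The angles $\varphi_e$ lie in
$[0,\pi C]$. A limit of such data can again be glued. Around $p$ the result winds through the angle
$2\sum\varphi_e>0$, with holonomy a rotation. So it is a $\kappa$-structure, and it is the limit of the given
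ones. Finally, on $X$ all $\lambda_e\leq2$.
\end{proof}

\subsection{The flat limit}\label{ss:flat}
Call a triangle $T$ \emph{degenerate} if its developed vertices lie on a geodesic. Suppose that each triple
is either nondegenerate or small compared with $\kappa^{-1/2}$. It then spans a convex geodesic triangle,
whose area, signed according to orientation, we call $a_T$. The signed angles of this triangle add up to
$\pi+\kappa a_T$ modulo $2\pi$. The number of triangles is even, so the rotation angle of $c$ satisfies
\begin{equation}\label{e:angle}
2\pi\beta\equiv\kappa\sum_T a_T \pmod{2\pi}.
\end{equation}
Consequently the function
\begin{equation}\label{e:U}
U=\frac{2\pi(\beta+1-2g)-4\pi k}{\kappa}
\end{equation}
equals $\sum a_T$ near $B_k$, and extends smoothly to $B_k$. Its value there is the sum $D$ of the signed
Euclidean areas of the developed triangles. We call $D$ the \emph{renormalized area}. It does not depend on
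the triangulation, and on $B_0$ it is the usual area.

When $\kappa=0$, write $P_i(z)=\chi(a_i)z+v_i$ and $Q_i(z)=\chi(b_i)z+v_i'$, where $\chi$ is a unitary character
and $v=(v_i,v_i')\in\CC^{2g}$. Then \eqref{e:rel} reads
\begin{equation}\label{e:cocycle}
\sum_{i=1}^g\big((1-\chi(b_i))\,v_i+(\chi(a_i)-1)\,v_i'\big)=0 .
\end{equation}
If $\chi\neq1$, the left side is a submersion as a function of $v$. If $\chi=1$, it is a submersion as a
function of $\chi$, unless all entries of $v$ lie on one real line through $0$. Let $Z\subset B_k$ be this
exceptional set and $B_k^\reg=B_k\setminus Z$. Note that $D=0$ on $Z$. Near $B_k^\reg$, the space $\calX$ is a
smooth manifold with boundary, and $\kappa$ is a boundary defining function. We fix an invariant collar.

\subsection{The first variation of area}
Let $\calC\subset X$ be the set of \emph{coaxial} metrics, those whose holonomy consists of rotations about
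one axis.

\begin{lemma}\label{l:smooth}
The space $X\setminus\calC$ is a manifold on which $dA\neq0$, and $A(\calC)\subset4\pi\ZZ$.
\end{lemma}

\begin{proof}
The map $c\colon SO(3)^{2g}\to SO(3)$ is a submersion at every point with finite centralizer \cite{Go}. This
gives the first claim. If the metric is coaxial, move the axis to $\{0,\infty\}$. No lift of $p$ lies on it, as
otherwise all lifts would have the same image. So $df/f$ is a meromorphic form on $M$ with a single zero, of
order $\beta-1$, and simple poles of residue $\pm1$. The number of poles is even, so $\beta$ is odd.
\end{proof}

A \emph{signed triangulation} is a triangulation of $M$ with the single vertex $p$, together with lengths
$\lambda_e$ obeying the strict triangle inequalities and a sign $\epsilon_T$ for each triangle. Let $r_T$ be the
Euclidean circumradius of $T$. If $\alpha$ is the Euclidean angle opposite the side $e$, set
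\[
d_{T,e}=\epsilon_T\,r_T\cos\alpha,\qquad\text{so that}\quad d_{T,e}^2+\lambda_e^2/4=r_T^2 .
\]
For the two triangles $T,T'$ adjacent to $e$, put $\mu_e=d_{T,e}+d_{T',e}$. We again write $D$ for
$\sum\epsilon_T\operatorname{area}(T)$. Elementary geometry and Euler's identity give
\begin{equation}\label{e:euler}
\partial D/\partial\lambda_e=\mu_e,\qquad 2D=\sum_e\mu_e\lambda_e .
\end{equation}
A Delaunay triangulation without degenerate triangles determines a signed triangulation, with $\epsilon_T$ the
sign of $a_T$.

\begin{lemma}\label{l:variation}
Let $x\in X\setminus\calC$ or $x\in B_k^\reg$, and fix a Delaunay triangulation of $x$.
\begin{enumerate}
\item[i)] If some triangle is degenerate, there is a tangent vector at $x$ which annihilates every $d\lambda_e$ but
not $dA$ (respectively $dD$).
\item[ii)] Otherwise the $\lambda_e$ are local coordinates. On $X$, the derivative $\partial A/\partial\lambda_e$ is
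positive, zero or negative according as $\mu_e$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the ends of some edge are antipodal. Widening the crescent along it adds a spherical lune.
This changes $A$ at a nonzero rate and changes no length.

If there is no such edge, then two triples with a pair of equal sides can be glued in exactly one way. The
holonomies near that of $x$ are then parametrized by the shapes of the triples, subject to the equations which
match their sides. If $T$ is degenerate, move one of its vertices at unit speed normally to the geodesic
containing $T$. The side lengths are stationary, so this defines a tangent vector at the smooth point $x$. Let
$s\neq s'$ be the signed distances from this vertex to the other two. The angle sum of $T$ changes at the rate
$\pm(\tan\frac s2-\tan\frac{s'}2)\neq0$, and so does $A$. In the flat case $a_T$ changes at the rate
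$\pm(s-s')/2\neq0$. This proves i).

A nondegenerate triple is locally determined by its sides, so in case ii) the $\lambda_e$ are coordinates.
Consider a convex spherical triangle with a side of length $\ell$, and let $\delta$ be the signed distance from
that side to the circumcenter. Differentiating the law of cosines shows that the derivative of the area with
respect to $\ell$ is $\tan\delta/\cos(\ell/2)$. Here $\lambda=2\sin(\ell/2)$ and
$\tan\delta=r_T\cos\alpha/\sqrt{1-r_T^2}$. By \eqref{e:angle},
\[
\frac{\partial A}{\partial\lambda_e}=m(d_{T,e})+m(d_{T',e}),\qquad
m(d)=\frac{d}{(1-\lambda_e^2/4)\sqrt{1-\lambda_e^2/4-d^2}} .
\]
The function $m$ is odd and strictly increasing, and ii) follows.
\end{proof}

\section{Critical points at infinity}

We explain how to decrease the area. Everything in this and the following sections has a mirror image, with
the same proof, in which $A-4\pi k$, $U$, $D$ and the signs $\epsilon_T$ are replaced by their negatives.

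\subsection{A lemma on inscribed polygons}
The equation $\mu_e=0$ says that the two triangles adjacent to $e$ have the same circumcircle. The next lemma
rules out a hierarchy of scales when this holds, or nearly holds, away from the shortest edges.

\begin{lemma}\label{l:polygon}
There are constants $\varepsilon_0,C_0>0$, depending only on $g$, with the following property. Suppose that a
signed triangulation has $\min\lambda_e=1$ and $\Delta:=\max|\mu_e|>0$, and that
\[
\mu_e\geq-\varepsilon_0\Delta\ \text{ for all } e,\qquad \mu_e\leq0\ \text{ whenever }\lambda_e>1 .
\]
Then $r_T\leq C_0$ for every $T$.
\end{lemma}

\begin{proof}
If not, there is a sequence of examples with $\varepsilon_0\to0$ and $R:=\max r_T\to\infty$. We may assume that the
triangulation and the set of edges of length $1$ are fixed, and that each of $\mu_e/\Delta$ and $(R-r_T)/\Delta$ has a
limit in $[0,\infty]$. Note that $\Delta\leq2R$. Call $e$ \emph{active} if $\mu_e/\Delta$ has a positive limit. Active
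edges exist and have length $1$. Let $S$ be the nonempty set of triangles with $R-r_T=o(\Delta)$.

For an edge $e$ between $T$ and $T'$, write $d=d_{T,e}$ and $d'=d_{T',e}$. Then
\[
|r_T-r_{T'}|\leq\big||d|-|d'|\big|\leq|\mu_e| .
\]
So an edge between $S$ and its complement is active. The dual graph is connected, so some triangle of $S$ has an
active side, whether or not $S$ contains all the triangles.

We claim that $d>0$ if $e$ is active and $T\in S$. If $T'\notin S$, then $|d|>|d'|$ and $d+d'>0$, which gives the
claim. If $T'\in S$, then $|d|-|d'|=o(\Delta)$, because $\lambda_e=1$ and both radii are large. Since $d+d'$ is
positive and comparable to $\Delta$, both $d$ and $d'$ are positive.

The number $d_{T,e}+i\lambda_e/2$ equals $r_Te^{i\alpha}$ if $\epsilon_T=1$, and $r_Te^{i(\pi-\alpha)}$ if $\epsilon_T=-1$.
Therefore
\begin{equation}\label{e:argsum}
\sum_{T\in S}\ \sum_{e\subset T}\arg(d_{T,e}+i\lambda_e/2)\equiv0\pmod\pi .
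\end{equation}
By the claim, each active side contributes $(1+o(1))/(2R)$. The other sides occur in pairs, one pair for each
inactive edge interior to $S$. For such an edge $\mu_e=o(R)$, and
\[
(d+i\lambda_e/2)(d'+i\lambda_e/2)=-r_T^2+d\mu_e+i\lambda_e\mu_e/2=-(1+o(1))R^2+i\lambda_e\mu_e/2 .
\]
Since $\lambda_e\leq2R$, the pair contributes $-(1+o(1))\lambda_e\mu_e/(2R^2)$ modulo $\pi$, which tends to $0$. This
is nonnegative if $\lambda_e>1$, and is $o(1/R)$ if $\lambda_e=1$. So the left side of \eqref{e:argsum} is congruent to
a positive number tending to $0$, which is absurd.
\end{proof}

\subsection{Blocked metrics}
\begin{definition}
A point $x\in X\setminus\calC$ is \emph{blocked} if $dA=\sum\nu_e\,d\lambda_e$ at $x$, where the sum runs over the
shortest edges and all $\nu_e\geq0$.
\end{definition}

By Farkas' lemma, $x$ is not blocked exactly when some tangent vector $V$ has $dA(V)=-1$ and $d\lambda_e(V)\geq0$
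for all shortest edges.

\begin{proposition}\label{p:blocked}
There are $\eta_0,C_1>0$ such that for every $A_0$ there is $s_0>0$ with the following property. If $x$ is blocked,
$A\leq A_0$ and $\sigma\leq s_0$, then $N\leq C_1\sigma$, and for some integer $k$
\[
\eta_0\sigma^2\leq A-4\pi k\leq C_1\sigma^2 .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l:variation}, a Delaunay triangulation of $x$ has no degenerate triangle. Moreover $\mu_e\geq0$ on the
shortest edges and $\mu_e=0$ on the others. Not all $\mu_e$ vanish, since $dA\neq0$. Rescale the signed triangulation
so that $\min\lambda_e=1$. Lemma~\ref{l:polygon} then bounds its radii, and hence $N/\sigma$ and $D$.

By \eqref{e:euler}, $D>0$. Also, our lengths form a critical point of the restriction of $D$ to the affine space on
which the shortest edges have length $1$. A smooth semialgebraic function has finitely many critical values, and there
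are finitely many combinatorial types. Hence $2\eta_0\leq D\leq C_1/2$ for suitable constants depending only on $g$.

Now take a sequence of blocked points with $A\leq A_0$ and $\sigma\to0$. After rescaling they are $\kappa$-structures
with $\kappa=\sigma^2$. By Lemma~\ref{l:compact}, a subsequence converges, modulo the group, to a point of some $B_k$.
Along it, $U=(A-4\pi k)/\sigma^2$ and $D$ have the same limit. So the inequalities hold for small $\sigma$.
\end{proof}

We shall use the absence of blocked points through the following observation. Let $Q$ be a closed invariant subset
of an open invariant set in $X\setminus\calC$. Suppose that $Q$ contains no blocked point, and let $\varepsilon>0$. Then on
that open set there is a vector field $V$ with
\begin{equation}\label{e:field}
dA(V)=-1,\qquad d\lambda_e(V)>-\varepsilon\ \text{ for all shortest edges at points of } Q .
\end{equation}
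Indeed, such fields exist locally by Lemma~\ref{l:compact}\,i), and the conditions are convex. While a trajectory is in
$Q$, the function $\sigma$ decreases at a rate of at most $\varepsilon$.

\begin{proposition}\label{p:chamber}
Let $I\subset\RR_+\setminus4\pi\ZZ$ be an open interval and $a\in I$. Then the inclusion $A^{-1}(a)\subset A^{-1}(I)$ is a
weak homotopy equivalence.
\end{proposition}

\begin{proof}
Take a compact subset of $A^{-1}(I)$. Its areas, together with $a$, lie in a compact interval $I'\subset I$. If $s$ is small,
then $\sigma\geq2s$ on the subset. Also, by Proposition~\ref{p:blocked}, $Q=\{A\in I',\ \sigma\leq2s\}$ contains no blocked
point. Take $V$ as in \eqref{e:field} with $\varepsilon=s/(4\pi)$, and flow each point with $A\geq a$ for the time $A-a<4\pi$.
Along the way $\sigma\geq s$, so the flow exists by Lemma~\ref{l:compact}\,iii). The mirror image of this construction moves
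the points with $A\leq a$. Together they deform the subset into $A^{-1}(a)$, fixing the points already there.
\end{proof}

\subsection{Descent in the flat limit}
We also need to know that a descending flat surface can be kept from growing.

\begin{lemma}\label{l:trap}
There is $C_2>0$ such that, at every point of $B_k$ with $D>0$ and $N\geq C_2\sigma$, some tangent vector $V$ satisfies
\[
dD(V)=-1,\qquad d\lambda_e(V)\geq0,\qquad dN_J(V)\leq0
\]
for all shortest edges $e$ and all minimal cut systems $J$.
\end{lemma}

\begin{proof}
Scale so that $\sigma=1$. If there is no such vector, then by Farkas' lemma
\[
dD=\sum\nu_e\,d\lambda_e-\sum\nu_J\,dN_J ,
\]
with nonnegative coefficients. By Lemma~\ref{l:variation} no triangle is degenerate. Put $\nu=\sum\nu_J$. Since
$0\leq\partial N_J/\partial\lambda_e\leq1$, we have $\mu_e\geq-\nu$ for all $e$. Also $\mu_e\leq0$ if $\lambda_e>1$, and
$\nu_e\leq\Delta+\nu$, where $\Delta=\max|\mu_e|$. By \eqref{e:euler}, $\Delta>0$ and
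\[
0<2D=\sum\nu_e-\nu N\leq6g(\Delta+\nu)-\nu N .
\]
If $N$ is large, this gives $\nu\leq\varepsilon_0\Delta$. But then Lemma~\ref{l:polygon} bounds $N$.
\end{proof}

\section{A neighborhood of the wall}

Fix $k\geq0$ and put
\[
u=A-4\pi k,\qquad Y=\{x\in X:|u|<2\pi\}.
\]
We write $Y^{<0}$, $Y^{\leq0}$, and so on, for the subsets of $Y$ defined by the sign of $u$. Their quotients are semianalytic,
so they can be triangulated compatibly. The coaxial metrics may be critical points of $u$, or singular points of $Y$. We show
that they do not affect low dimensional homotopy.

\begin{lemma}\label{l:coaxial}
The pair $(Y^{\leq0},Y^{<0})$ is $(2g-3)$-connected.
\end{lemma}

\begin{proof}
We may pass to the circle bundle of framed metrics. It suffices to show that each point with $u=0$ has arbitrarily small
neighborhoods $O$ for which $O\cap\{u<0\}$ is nonempty and $(2g-4)$-connected. A finely triangulated map from a complex of
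dimension $\leq2g-3$ can then be pushed off $\{u=0\}$, one skeleton at a time, as in \cite{EW}. Away from $\calC$ this local
statement follows from Lemma~\ref{l:smooth}.

At a coaxial point with axis $\xi$, write the equation for the holonomy as
\[
\log(c\,R_u^{-1})=0\in\mathfrak{so}(3),
\]
where $R_u$ is the rotation through $u$ about $0$. The holonomy is nontrivial. By \cite{Go}, the differential of $c$ has image
$\xi^\perp$, and on its kernel the second derivative of the $\xi$-component is the cup product of cocycles. The holonomy acts on
$\xi^\perp\cong\CC$ by a nontrivial unitary character. On the corresponding cohomology group, the cup product is a Hermitian form
of signature $(g-1,g-1)$, by Hodge theory.

Solve the two equations in $\xi^\perp$ by the implicit function theorem, keeping $u$ as a coordinate. Then apply the Morse lemma
with parameters to the third. The equation becomes
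\[
|y_+|^2-|y_-|^2=h(z,u),\qquad y_\pm\in\RR^{2g-2},
\]
where $z$ denotes the remaining coordinates and $h(0,0)=0$. Let $O$ be given by $|y_+|^2+|y_-|^2<\varepsilon$, with $(z,u)$ in a
ball so small that $|h|<\varepsilon$.

Shrink the shorter of $y_+$ and $y_-$ radially to zero, adjusting the length of the other. This deforms $O\cap\{u<0\}$ onto a
family of spheres $S^{2g-3}$ of radius $|h|^{1/2}$ over a half ball. Consider a map into this family from a complex of dimension
$\leq2g-4$. On the open subset where $h\neq0$, the direction of the surviving vector is a map to $S^{2g-3}$. It is homotopic to a
fixed constant, for reasons of dimension. The homotopy extends continuously over $\{h=0\}$, where the radius vanishes. The map
has now been deformed into a section over the half ball, which is contractible.
\end{proof}

Take $s_0$ from Proposition~\ref{p:blocked}, with $A_0=4\pi k+2\pi$, and decrease it so that $C_1s_0^2<2\pi$. Fix
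$0<\eta<\min(\eta_0,1/2)$ and define the open set
\begin{equation}\label{e:W}
W=\{x\in Y:\ u<\eta\,\min(\sigma,s_0)^2\}.
\end{equation}

\begin{proposition}\label{p:W}
The pair $(W,Y^{<0})$ is $(2g-3)$-connected. If $k=0$, then $W$ is empty.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:blocked}, $Q=\{0<u\leq\eta\sigma^2,\ \sigma\leq s_0\}$ contains no blocked point. Take $V$ on $Y^{>0}$ as in
\eqref{e:field}, with $\varepsilon=1/(2s_0)$. Along a trajectory in $W$, the function $u$ decreases at rate $1$, while
$\min(\sigma,s_0)^2$ decreases at a rate of at most $1$. So the trajectory stays in $W$, and $\min(\sigma,s_0)^2$ keeps at least
half of its initial value.

Cutting $V$ off near $u=0$, we can therefore push any compact subset of $W$ into $\{u\leq\varepsilon'\}$, for every
$\varepsilon'>0$, inside a cocompact set independent of $\varepsilon'$. For small $\varepsilon'$ it then lies in an invariant
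regular neighborhood of $Y^{\leq0}$ in $W$. Thus $Y^{\leq0}\subset W$ is a weak equivalence, and Lemma~\ref{l:coaxial} applies.
If $k=0$, then $Y^{\leq0}$ is empty, and hence so is $W$.
\end{proof}

\section{Flat surfaces with planar ends}

In this section $k\geq1$ and $B=B_k$. Here a set is called cocompact if it is compact modulo the group \emph{and} scaling.

\subsection{The complex leaves}
For fixed $\chi\neq1$, equation \eqref{e:cocycle} defines a complex hyperplane in $\CC^{2g}$. To include $\chi=1$, we replace
this point of the character torus by the real projective space of lines through it. Near the new divisor write
$\chi=\exp(it\xi)$, with $\xi$ a unit vector and $t\in\RR$. Divided by $t$, the left side of \eqref{e:cocycle} is a nonzero
linear form in $v$ which is smooth in $(t,\xi)$. So every point $\hat\chi$ of the blown up torus determines a hyperplane
$H_{\hat\chi}$.

Let $\hB$ be the space of pairs consisting of a point of $B$ and a point $\hat\chi$ above its character, such that
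$v\in H_{\hat\chi}$. It is a smooth manifold on which $\Gamma$ acts. The projection $\hB\to B$ is proper, and is a diffeomorphism
over $\{\chi\neq1\}$. After framing, the level sets of $\hat\chi$ are complex manifolds with local coordinate $v\in H_{\hat\chi}$.
We call them \emph{leaves}, and write $\calL$ for the Levi form along them.

Given a triangulation, each $w\in H_{\hat\chi}$ assigns a developed vector $w_e$ to each edge. It is linear in $w$ and defined
up to a fixed unimodular factor. Put $|w|^2=\sum_e|w_e|^2$, which is a norm. Since $\lambda_e=|v_e|$, the functions $N_J^2$ and $D$
are Hermitian forms in $v$.

\begin{lemma}\label{l:signature}
There is $c_0>0$ such that, for every $\hat\chi$ and every triangulation, $D(w)\leq-c_0|w|^2$ on some complex subspace of
$H_{\hat\chi}$ of dimension $g-1$. The same holds for $-D$.
\end{lemma}

\begin{proof}
The solution space of \eqref{e:cocycle} is $H^1(M,p;\CC_\chi)$, which surjects onto $H^1(M;\CC_\chi)$. If $w$ is represented by a
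closed form $\omega$, then $D(w)=\frac i2\int\omega\wedge\bar\omega$, as one sees by taking $\omega$ constant on each triangle. By
Hodge theory this form on $H^1(M;\CC_\chi)$ has signature $(g-1,g-1)$ for $\chi\neq1$. For $\chi=1$ it has signature $(g,g)$, and
restriction to a hyperplane removes at most one direction of each sign. The uniform bound follows from the continuity of eigenvalues,
because the blown up torus is compact and there are finitely many triangulations modulo $\Gamma$.
\end{proof}

\subsection{Barriers}
Let $\rho_j$ be the tangent vector at the pole $w_j$ which is dual to $d(1/f)$. It is defined up to a unimodular factor and is
homogeneous of degree one under scaling. The pointed curve $(M,p,w_1,\dots,w_k)$ and the vectors $\rho_j$ depend smoothly on the
point of $\hB$.

Along a leaf they depend holomorphically on $v$. To see this, represent $w\in H_{\hat\chi}$ by a closed $\CC_\chi$-valued form
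$\omega_w$ which is linear in $w$ and vanishes near all the marked points. For small $w$, the structure with coordinate $v+w$ is given
by $df+\omega_w$. Its Beltrami coefficient is holomorphic in $w$, and the local coordinates $1/f$ at the poles are unchanged.

\begin{lemma}\label{l:barrier}
There are invariant functions $b_0,b_1>0$, homogeneous of degree two, continuous on $B$ and smooth on $\hB$, such that:
\begin{enumerate}
\item[i)] $\log b_0$ and $\log b_1$ are plurisubharmonic along the leaves;
\item[ii)] for every $C$, the set $\{b_0\leq Cb_1\}$ is cocompact;
\item[iii)] $b_0\leq N^2/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the poles, and let $L$ be the cotangent line at $w_1$ on $\overline{\calM}_{g,k+1}$. By \cite[Theorem 0.4]{Ke}, $L$ is nef and
big, and every subvariety on which it is not big lies in the boundary. By Nakamaye's theorem \cite{Na}, in the form valid on any
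projective variety \cite{Bi}, the augmented base locus of a nef divisor is the union of these subvarieties. We apply this on the coarse
space. Let $\partial$ be an effective Cartier divisor whose support is the boundary, with canonical section $s_\partial$. We obtain an
integer $a>0$ and a divisor $H$ such that $H$ and $H-\partial$ are very ample, and such that $aL-H$ has sections $t_m$ with no common zero
off the boundary.

Let $h_i$ and $h_i'$ be bases of sections of $H$ and $H-\partial$. The products $t_mh_i$ and $t_ms_\partial h_i'$ are sections of $aL$, so
they can be evaluated on $\rho_1^{\otimes a}$. Define
\[
b_0^{\,a}=\sum\big|(t_mh_i)(\rho_1^{\otimes a})\big|^2,\qquad
b_1^{\,a}=\sum\big|(t_ms_\partial h_i')(\rho_1^{\otimes a})\big|^2,
\]
where the sums run over $m$, $i$ and all orderings of the poles. Along a leaf these are sums of squared moduli of holomorphic functions,
which proves i).

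For each ordering, the ratio of the second sum to the first is $\sum|s_\partial h_i'|^2/\sum|h_i|^2$. This is a continuous function on
$\overline{\calM}_{g,k+1}$ which vanishes on the boundary. So on $\{b_0\leq Cb_1\}$ the pointed curve stays in a compact subset of
$\calM_{g,k+1}$. The flat metric depends continuously on this curve, up to scale, and triviality of the holonomy around each $w_j$ is a
closed condition. This proves ii).

For iii) we may multiply $b_0$ by a constant. It is thus enough to show that $\|\rho_1\|\leq CN$ in a continuous metric on $L^{-1}$ over
$\overline{\calM}_{g,k+1}$. A lift of $w_1$ lies in the hull of some maximal disc. This disc develops onto $\{|z-z_0|>R\}\cup\{\infty\}$. Since
its hull contains $\infty$, its ideal points are not contained in an open half circle. Two of them are therefore at least $R$ apart, and
$R\leq4gN$ by Lemma~\ref{l:compact}. Inverting $\zeta=R/(f-z_0)$ gives a holomorphic map $\iota$ from the unit disc to $M$. It satisfies
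$\iota(0)=w_1$ and $\iota'(0)=\rho_1/R$, and it sends no other point to a marked point.

It remains to bound $\|\iota'(0)\|$. Near a given stable curve, choose a holomorphic coordinate disc $\{|y|<1\}$ around $w_1$ in the fibers of
the universal curve, free of other special points. The hyperbolic metrics of the punctured fibers vary continuously away from the nodes and
punctures \cite{Wo}. Hence their injectivity radius along $|y|=1/2$ is bounded below. By the Schwarz--Pick lemma, $\iota$ maps the circle
$|\zeta|=r$ to an essential loop of length at most $2\pi/\log(1/r)$. So there is a uniform $r_0$ such that $\iota(\{|\zeta|<r_0\})$ misses
$|y|=1/2$, and hence lies in $|y|<1/2$. Cauchy's estimate and the compactness of $\overline{\calM}_{g,k+1}$ finish the proof.
\end{proof}

The function $N^2$ is locally a minimum of Hermitian forms. It can therefore be smoothed while keeping an upper bound for its Levi form.

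\begin{lemma}\label{l:smoothing}
For every cocompact $Q\subset\hB$ there is a continuous invariant function $\tN^2$, homogeneous of degree two, with
$N^2/2\leq\tN^2\leq2N^2$, which is smooth near $Q$ and satisfies $\calL(\tN^2)(w)\leq2|w|^2$ on $Q$. Here $|w|$ is computed in any Delaunay
triangulation.
\end{lemma}

\begin{proof}
There is $\gamma\in(0,\log2)$ such that, on a cocompact neighborhood of $Q$, no cut system with $\log N_J^2\leq\log N^2+3\gamma$ contains a
diagonal. Otherwise a limit of counterexamples would be minimal, hence free of diagonals by Lemma~\ref{l:compact}, and this property is open.

Let $m(t_1,\dots,t_n)$ be the convolution of $\min t_i$ with a product of copies of one even bump function of integral one, supported in
$[-\gamma,\gamma]$. It is smooth, concave and nondecreasing, and it commutes with the addition of constants. It is unchanged when an argument
exceeding the minimum by more than $2\gamma$ is deleted. On the neighborhood put
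\[
\log\tN^2=m\big((\log N_J^2)_J\big),
\]
where $J$ runs over the cut systems without diagonals. By the choice of $\gamma$, the index set can be taken locally constant, so $\tN^2$ is
smooth. Away from $Q$, interpolate with $N^2$.

Let $c_J\geq0$ be the partial derivatives of $m$; they have sum $1$. The concavity of $m$ and the Cauchy--Schwarz inequality give
\[
\frac{\calL(\tN^2)}{\tN^2}=\calL(\log\tN^2)+|\partial\log\tN^2|^2\leq\sum_Jc_J\frac{\calL(N_J^2)}{N_J^2}.
\]
Finally, $\calL(N_J^2)(w)=\sum_{e\in J}|w_e|^2\leq|w|^2$.
\end{proof}

\subsection{The Lefschetz theorem for the renormalized area}
\begin{proposition}\label{p:flat}
Given $C,\eta>0$, there is $\eta'\in(0,\eta)$ with the following property. Let $(K,K_0)$ be a finite simplicial pair with $\dim K\leq g-2$. Let
$h\colon K\to B\cap\{D>0\}$ be a map such that $N<C\sigma$ and $D<\eta'\sigma^2$ on $h(K_0)$. Then $h$ can be deformed in $B^\reg$ to a map into
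$\{D<\eta\sigma^2\}$, in such a way that $K_0$ remains in $\{D<\eta\sigma^2\}$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: The constants.}
The set $\{N\leq C\sigma\}$ is cocompact, so we can choose $T_0$ with $T_0b_1\geq4N^2$ on it. Below, $T$ will be a number in $[T_0,T_0+1]$. Put
\[
b=b_0+Tb_1,\qquad E=D+\delta\tN^2,
\]
where $\tN^2$ is as in Lemma~\ref{l:smoothing} and $0<\delta<\min(c_0/2,\eta)$. Note that $\log b$ is plurisubharmonic along the leaves.

Where $E\leq\delta b$, we have $D\leq\delta(Tb_1-N^2/4)$. If also $D>0$, then $b_0\leq N^2/4<(T_0+1)b_1$. So the point lies in a fixed cocompact
set, on which $b_1/\sigma^2$ is bounded. We can therefore fix $\delta$, independently of $T$ and $\tN$, so that
\begin{equation}\label{e:target}
\{E\leq\delta b\}\subset\{D<\eta\sigma^2\}.
\end{equation}
Set $\eta'=\delta$. The set $\{\chi=1\}$ has codimension $2g-2$ in the manifold $\{D>0\}$. After a small perturbation, $h$ avoids it and so lifts
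to $\hB$. On $h(K_0)$ we have $E<3\delta N^2<\delta b$.

\smallskip
\noindent\textbf{Step 2: A proper function.}
Let $\Omega=\{E\geq\delta b\}$, regarded in the quotient of $\hB$ by the group and by scaling. On it consider
\[
\Phi=\log E-\log b_1,\qquad \Psi=\log E-\log(\delta b)\geq0 .
\]
Since $\Phi\geq\log(\delta b_0/b_1)$, the sublevel sets of $\Phi$ are compact. Choose $t$ larger than the maximum of
$\log((D+2\delta N^2)/b_1)$ on $h(K)$. Now take $\tN^2$ to be smooth near $Q=\{\delta b_0\leq e^{t+1}b_1\}$, and take $T$ to be a regular value of
$(E/\delta-b_0)/b_1$ there. Near $\{\Phi\leq t\}$, the set $\Omega$ is then a smooth manifold with boundary, and $\Psi$ defines its boundary. The
part of $h(K)$ lying in $\Omega$ is contained in $\{\Phi<t\}$.

By Lemmas~\ref{l:signature} and \ref{l:smoothing}, at each point of $Q$ the form $\calL(E)$ is negative definite on a complex subspace of dimension
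$g-1$. Hence so are $\calL(\log E)$, $\calL(\Phi)$ and $\calL(\Psi)$ at points of $\Omega$. The functions $\Phi$ and $\Psi$ are constant on the complex
lines through the origin, so this subspace injects into the tangent space of the projectivized leaf. These properties survive a small $C^2$
perturbation of $\Phi$ on a compact set. We may thus assume that, on $\{\Phi\leq t\}$, both $\Phi$ and $\Phi|_{\partial\Omega}$ are Morse functions and
$d\Phi\neq0$ along $\partial\Omega$, and that $t$ is a regular value of both.

\smallskip
\noindent\textbf{Step 3: The indices.}
By Morse theory for manifolds with boundary (see \cite{La}), $\partial\Omega\cup\{\Phi\leq t\}$ is obtained from $\partial\Omega$, up to homotopy, by
attaching cells of two kinds. An interior critical point of index $i$ gives an $i$-cell. A critical point of $\Phi|_{\partial\Omega}$ of index $i$
at which $d\Phi=-\nu\,d\Psi$ with $\nu>0$ gives an $(i+1)$-cell.

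Suppose a real function has a critical point at which its Levi form is negative definite on $\CC^{g-1}$. Then its Hessian has index at least $g-1$.
Otherwise the Hessian would be nonnegative on a real subspace of $\CC^{g-1}$ of dimension $g$, and such a subspace contains a complex line.

Apply this to $\Phi$ at an interior critical point, and to $\Phi+\nu\Psi$ at a boundary one. In the second case, restriction to the boundary lowers the
index by at most one. So all the cells have dimension at least $g-1$. Consequently $h$ can be deformed in $\hB$, relative to $K_0$, into
$\{E\leq\delta b\}$. By \eqref{e:target} it then lies in $\{D<\eta\sigma^2\}$.

Finally, the preimage of $Z$ in $\hB$ consists of the points over $\chi=1$ at which $v$ is a complex multiple of a real vector in $H_{\hat\chi}$. This is
a submanifold of codimension $2g-1$, while the homotopy has dimension at most $g-1$. After a small perturbation the homotopy avoids it, and so projects to
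$B^\reg$.
\end{proof}

\begin{remark}
The planar ends enter only through Lemma~\ref{l:barrier}, and they are indispensable. For $k=0$ the form $D$ has the same signature, but the set
$\{D<\eta\sigma^2\}$ is empty for small $\eta$.
\end{remark}

\section{The topology of the solution space}

\subsection{Crossing a wall}
We return to the notation $u$, $Y$, $W$ of \S5.

\begin{proposition}\label{p:wall}
If $k\geq1$, the pairs $(Y,Y^{<0})$ and $(Y,Y^{>0})$ are $(g-2)$-connected. If $k=0$, then $Y$ is weakly contractible.
\end{proposition}

\begin{proof}
Suppose that $k\geq1$. We treat the first pair, the second being its mirror image. Let $h$ be a map of a disc of dimension $\leq g-2$ into $Y$ which sends the
boundary into $Y^{<0}$. By Proposition~\ref{p:W} it suffices to deform $h$ into $W$, relative to the boundary.

\smallskip
\noindent\textbf{Step 1: Rescaling.}
Put $C=2\max(C_1,C_2)+2$, and take $\eta'$ from Proposition~\ref{p:flat} for the constants $2C$ and $\eta$. For small $\kappa>0$, identify $X$ with $\calX_\kappa$,
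and from now on measure $\sigma$ and $N$ in $\calX_\kappa$. Then $U=u/\kappa$. If $\kappa$ is small, $\sigma\geq2$ on the image of $h$. Let $\tau(U)=U/(1+U)$ and define
the cocompact sets
\begin{gather*}
\Omega_\kappa=\{\eta'/4\leq U\leq2\pi/\kappa,\ \ \sigma\geq1+\tau(U)\},\\
P_\kappa=\{x\in\Omega_\kappa:\ N\leq C-\tau(U)\}.
\end{gather*}
They contain no coaxial metrics. The term $\tau(U)$ serves only to make certain inequalities strict. By Lemma~\ref{l:compact}, any sequence of points of $P_\kappa$ with
$\kappa\to0$ subconverges, modulo the group, to a flat structure. The limit lies in $B_k$, because $0<u\leq2\pi$. It therefore lies in the cocompact set
\[
P_0=\{x\in B_k:\ D\geq\eta'/4,\ \sigma\geq1,\ N\leq C\}\subset B_k^\reg .
\]

\smallskip
\noindent\textbf{Step 2: Descent into $P_\kappa$.}
We claim that if $\kappa$ is small, then at each point of $\Omega_\kappa$ with $N\geq C-\tau(U)$ there is a tangent vector $V$ with $dU(V)=-1$ such that
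\begin{enumerate}
\item[a)] if $\sigma=1+\tau(U)$, then $d\lambda_e(V)>-\tau'(U)$ for all shortest edges;
\item[b)] if $N=C-\tau(U)$, then $dN_J(V)<\tau'(U)$ for all minimal cut systems.
\end{enumerate}
First let $N>C-\tau(U)$. If $\sigma>1+\tau(U)$, we only need $dU\neq0$. If $\sigma=1+\tau(U)$, then $N>C_1\sigma$, and the unscaled systole is at most
$2\sqrt\kappa\leq s_0$. By Proposition~\ref{p:blocked} the point is not blocked, which gives a).

Now suppose that the claim fails along a sequence of points with $N=C-\tau(U)$ and $\kappa\to0$. Pass to a limit in $P_0$, where $N\geq2C_2$. If $\sigma\leq2$ at the
limit, take the vector given by Lemma~\ref{l:trap}. If $\sigma>2$, then a) is eventually void, and we take the multiple of the scaling vector with $dD(V)=-1$. In both cases
the relevant inequalities are strict at the limit, since $\tau'>0$. The vector extends to a field tangent to the nearby fibers $\calX_\kappa$, and we have a contradiction. This
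proves the claim.

A partition of unity gives a vector field $V$ with these properties near the closed set $\Omega_\kappa\cap\{N\geq C-\tau(U)\}$. Multiply it by a cutoff function which is supported
in $\{U>\eta'/4\}$ and equals $1$ on the part of this set where $U\geq\eta'/2$. By a), the resulting flow preserves $\Omega_\kappa$, so it exists there for all positive times. By b),
it preserves $P_\kappa$. After the time $2\pi/\kappa$, it has carried the image of $h$ into
\[
P_\kappa\cup\{U\leq\eta'/2,\ \sigma\geq1\},
\]
without moving the boundary of the disc.

\smallskip
\noindent\textbf{Step 3: Passing to the flat limit.}
Triangulate the disc finely. Let $K$ be the union of the closed simplices which meet $\{U\geq3\eta'/4\}$. Let $K'$ be the union of the others, and $K_0=K\cap K'$. Then
$h(K)\subset P_\kappa$ and $h(K')\subset W$, and $K$ is disjoint from the boundary.

If $\kappa$ is small, the collar of \S\ref{ss:flat} moves $P_\kappa$ into $B_k\cap\{D>0\}$, and changes $\sigma$, $N$ and $U$ as little as we like. We obtain a map from $K$ to which
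Proposition~\ref{p:flat} applies. Follow the collar by the homotopy given there. The result is a homotopy of $h|_K$, in the smooth part of $\calX$, which ends in the open set
$\{U<\eta\sigma^2\}$ and keeps $K_0$ inside it.

Push this compact homotopy slightly off $\{\kappa=0\}$, keeping its initial map fixed, and rescale each structure to curvature one. The condition $U<\eta\sigma^2$ is invariant under
rescaling. Along the homotopy in $X$, both $|u|$ and the systole are as small as we please. So it lies in $Y$, ends in $W$, and keeps $K_0$ in $W$. By the homotopy extension property it
extends over $K'$ within $W$, relative to the boundary of the disc. This proves the first statement.

\smallskip
Finally let $k=0$, and let $h$ map a sphere of any dimension into $Y$. Steps 1 and 2 apply with any $\eta'<\eta$. Since $W$ is empty, they deform all of $h$ into $P_\kappa$. The collar
carries it into $B_0$, which is contractible. We push the null homotopy off $\{\kappa=0\}$ as before. The collar also shows that $Y$ is not empty.
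\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:chamber}, the spaces $\calS(\beta)$ with $4\pi k<A<4\pi(k+1)$ all have one weak homotopy type, say $\calS_k$. At the wall $A=4\pi k$, we have $Y^{>0}\simeq\calS_k$, and
$Y^{<0}\simeq\calS_{k-1}$ if $k\geq1$. By Proposition~\ref{p:wall}, $\calS_0$ is weakly contractible. For $k\geq1$, both inclusions
\[
Y^{<0}\subset Y\supset Y^{>0}
\]
induce bijections on $\pi_i$ for $i\leq g-3$. By induction, every $\calS_k$ and every $Y$ is $(g-3)$-connected.

If $\beta=2g-1+2k$, then $\calS(\beta)=Y^{\leq0}\cap Y^{\geq0}$. By Proposition~\ref{p:wall} and Lemma~\ref{l:coaxial}, the pairs $(Y,Y^{\leq0})$ and $(Y,Y^{\geq0})$ are $(g-2)$-connected. The
relative Mayer--Vietoris sequence gives
\[
H_i(Y,\calS(\beta))\cong H_i(Y,Y^{\leq0})\oplus H_i(Y,Y^{\geq0})=0,\qquad i\leq g-2 .
\]
Hence $\widetilde H_i(\calS(\beta))\cong\widetilde H_i(Y)=0$ for $i\leq g-3$.
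\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stable}]
On Borel constructions, $F$ has homotopy fiber $\calS(\beta)$, and its target is a $K(\Gamma,1)$. Parts a) and b) follow from the spectral sequence and the homotopy sequence of this fibration.
For c), note that $(2g-3)/3\leq g-3$ when $g\geq6$. In these degrees $H^*(\calM_{g,1};\QQ)$ is the stated polynomial ring, by the Madsen--Weiss theorem \cite{MaW}, its version with a marked point
\cite{Lo}, and Harer stability in the range of \cite{RW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:spec}]
Suppose that no metric in $\calS(\beta)$ has the eigenvalue $2$. Then $\calS(\beta)\to\calT$ is a local homeomorphism by \cite[Theorem 1]{MZ}. It is proper by \cite[Theorem E]{MP2}, so it is a
covering. Since $\calS(\beta)$ is connected and $\calT$ is simply connected, each conformal class contains exactly one solution. This solution is nondegenerate, so the Leray--Schauder degree is
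$\pm1$. But $k\geq1$, and then the degree \eqref{e:degree} is at least $2g$.
\end{proof}

\begin{thebibliography}{BDM}

\bibitem[AF]{AF} A. Andreotti and T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).

\bibitem[BDM]{BDM} D. Bartolucci, F. De Marchis and A. Malchiodi, \emph{Supercritical conformal metrics on surfaces with conical singularities}, Int. Math. Res. Not. (2011).

\bibitem[BT]{BT} D. Bartolucci and G. Tarantello, \emph{Liouville type equations with singular data and their applications to periodic multivortices for the electroweak theory}, Comm. Math. Phys. 229 (2002).

\bibitem[Bi]{Bi} C. Birkar, \emph{The augmented base locus of real divisors over arbitrary fields}, Math. Ann. 368 (2017).

\bibitem[CLW]{CLW} C.-L. Chai, C.-S. Lin and C.-L. Wang, \emph{Mean field equations, hyperelliptic curves and modular forms: I}, Camb. J. Math. 3 (2015).

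\bibitem[CL1]{CL1} C.-C. Chen and C.-S. Lin, \emph{Sharp estimates for solutions of multi-bubbles in compact Riemann surfaces}, Comm. Pure Appl. Math. 55 (2002).

\bibitem[CL2]{CL2} C.-C. Chen and C.-S. Lin, \emph{Mean field equation of Liouville type with singular data: topological degree}, Comm. Pure Appl. Math. 68 (2015).

\bibitem[ChL]{ChL} Z. Chen and C.-S. Lin, \emph{Structure of critical points of multiple Green functions on flat torus and applications}, arXiv:2610.07830.

\bibitem[ChZ]{ChZ} Z. Chen and S. Zhang, \emph{Exact counting of spherical metrics with one conical singularity on rectangular tori}, arXiv:2608.30174.

\bibitem[EW]{EW} S. Eilenberg and R. L. Wilder, \emph{Uniform local connectedness and contractibility}, Amer. J. Math. 64 (1942).

\bibitem[Er]{Er} A. Eremenko, \emph{Metrics of constant positive curvature with conic singularities. A survey}, arXiv:2103.13364.

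\bibitem[EMP]{EMP} A. Eremenko, G. Mondello and D. Panov, \emph{Moduli of spherical tori with one conical point}, Geom. Topol. 27 (2023).

\bibitem[ErW]{ErW} J. Erickson and K. Whittlesey, \emph{Greedy optimal homotopy and homology generators}, Proc. 16th ACM--SIAM Symposium on Discrete Algorithms (2005).

\bibitem[Go]{Go} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Ke]{Ke} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[KP]{KP} R. Kulkarni and U. Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. 216 (1994).

\bibitem[La]{La} F. Laudenbach, \emph{A Morse complex on manifolds with boundary}, Geom. Dedicata 153 (2011).

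\bibitem[LW]{LW} C.-S. Lin and C.-L. Wang, \emph{Elliptic functions, Green functions and the mean field equations on tori}, Ann. of Math. 172 (2010).

\bibitem[Lo]{Lo} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. 5 (1996).

\bibitem[MaW]{MaW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[MW]{MW} R. Mazzeo and H. Wei\ss, \emph{Teichm\"uller theory for conic surfaces}, in Geometry, Analysis and Probability, Progr. Math. 310, Birkh\"auser, 2017.

\bibitem[MZ]{MZ} R. Mazzeo and X. Zhu, \emph{Conical metrics on Riemann surfaces, II: spherical metrics}, arXiv:1906.09720.

\bibitem[MP1]{MP1} G. Mondello and D. Panov, \emph{Spherical metrics with conical singularities on a 2-sphere: angle constraints}, Int. Math. Res. Not. (2016).

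\bibitem[MP2]{MP2} G. Mondello and D. Panov, \emph{Spherical surfaces with conical points: systole inequality and moduli spaces with many connected components}, Geom. Funct. Anal. 29 (2019).

\bibitem[MP3]{MP3} G. Mondello and D. Panov, \emph{On decorated representation spaces associated to spherical surfaces}, arXiv:2305.07160.

\bibitem[Na]{Na} M. Nakamaye, \emph{Stable base loci of linear series}, Math. Ann. 318 (2000).

\bibitem[RW]{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016).

\bibitem[SS]{SS} P. Schmutz Schaller, \emph{Systoles and topological Morse functions for Riemann surfaces}, J. Differential Geom. 52 (1999).

\bibitem[Th]{Th} W. Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. 1 (1998).

\bibitem[Tr1]{Tr1} M. Troyanov, \emph{Les surfaces euclidiennes \`a singularit\'es coniques}, Enseign. Math. 32 (1986).

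\bibitem[Tr2]{Tr2} M. Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. 324 (1991).

\bibitem[Ve]{Ve} W. Veech, \emph{Flat surfaces}, Amer. J. Math. 115 (1993).

\bibitem[Wo]{Wo} S. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. 31 (1990).

\end{thebibliography}

\end{document}
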